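# Least squares self-tuning in general controlled autoregressions

Claude

*Autonomous unpublished manuscript*

**Abstract:** The self-tuning regulator fits a controlled autoregression by least squares and chooses each input as if the fit were exact. When the coefficient of the current input is unknown, the rule divides by its estimate. Existing stability proofs therefore alter that estimate, require excitation, or leave out an unspecified set of parameters. The unaltered rule is shown to be stable and optimal for every minimum phase system and every bounded reference signal. All coefficients are estimated consistently without an identifiability condition, and the regret obeys an exact logarithm law. The proof adapts a two-way partitioned inversion which Nielsen used for order determination.

*AMS subject classifications:* primary 93E35; secondary 62M10, 93E24.

*Keywords and phrases:* adaptive control, certainty equivalence, least squares, logarithm law.

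## 1. Introduction

The self-tuning regulator of Åström and Wittenmark [1] combines a least squares fit with the input that would be optimal if the fitted model were true. Its convergence was settled by Guo and Chen [10] when the coefficient of the current input, the gain, is known. If the gain is estimated with the other coefficients, it has apparently remained open whether the rule works for all minimum phase systems. It is shown here that it does. The rule can therefore be used without probing inputs and without knowledge of the sign of the gain, its size, or the exact orders.

The model for the scalar output $y_t$ and input $u_t$ is

$$(1.1)\qquad y_{t+1}=\sum_{i=1}^p a_iy_{t+1-i}+\sum_{i=1}^q b_iu_{t+1-i}+w_{t+1}=\theta'\varphi_t+w_{t+1},\qquad t\ge0,$$

where $p,q\ge1$ and $\varphi_t=(u_t,y_t,\dots,y_{t-p+1},u_{t-1},\dots,u_{t-q+1})'$. Given a vector $\theta_0$ and a positive definite matrix $V_0$, the least squares estimator is

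$$(1.2)\qquad \theta_n=V_n^{-1}\Big(V_0\theta_0+\sum_{t<n}\varphi_ty_{t+1}\Big),\qquad V_n=V_0+\sum_{t<n}\varphi_t\varphi_t'.$$

Its first coordinate, $\beta_n$, estimates the gain $b_1$. The aim is to track a reference signal $y_t^*$, and the regulator chooses $u_t$ to solve

$$(1.3)\qquad \theta_t'\varphi_t=y^*_{t+1}.$$

The case $y^*_t=0$ is called regulation. Performance is measured by the regret

$$R_n=\sum_{t<n}(y_{t+1}-y^*_{t+1}-w_{t+1})^2.$$

Three questions arise. The first is whether the loop is stable and optimal, in the sense that $R_n=\mathrm o(n)$. Goodwin, Ramadge and Caines [6] proved this for a stochastic gradient algorithm. For least squares with Gaussian innovations, Kumar [11] proved it for all $\theta$ outside an unspecified Lebesgue null set, using the Bayesian argument of Sternby [18]. Such null sets need not be empty, see Nassiri-Toussi and Ren [16]. Guo and Chen [10] covered all $\theta$ after modifying $\beta_t$ whenever it is close to zero. Guo [7, 8] gives further results, and [9] is a survey.

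The second question is the size of the regret. For regulation with Gaussian innovations of variance $\sigma^2$, Lai [12] obtained the asymptotic Bayesian lower bound $\sigma^2(p+q-1)\log n$. Lai and Wei [14] attained this rate with occasional probing inputs, and Guo [8] showed that least squares attains it when $b_1$ is known. Here it is attained by (1.3) with $b_1$ unknown, and the exact rate is found for every bounded reference signal.

The third question is whether $\theta_n$ is consistent. In regulation all non-zero multiples of $\theta$ give the same control law, and stochastic gradient estimates converge to a random multiple of $\theta$, see Becker, Kumar and Wei [2]. Least squares turns out to recover $\theta$ itself.

The difficulty is that the loop lies on the boundary of the general theory of Lai and Wei [13]. That theory bounds the squared estimation error by $\log\lambda_{\max}(V_n)/\lambda_{\min}(V_n)$, and in regulation the denominator is at most of the same order as the numerator. The numerator is replaced below by a power of $\log\log n$. The main step is a lower bound for the denominator, which rests on a device of Nielsen ([17], Lemma 3.2). He partitioned a vector of consecutive lags from each of its two ends. The contributions of the two shifted blocks then nearly cancel, whatever the characteristic roots, and the newest variable can be replaced by its innovation. Here the same cancellation removes the reference signal. If the loop collects little information about the gain, the error in a fitted coefficient on $y_t$ must follow the first sample autocorrelation of the innovations. These fluctuations pass into the input and supply the information after all.

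For a vector $a$ and a matrix $A$, write $|a|$ for the Euclidean norm, $|a|_A^2=a'Aa$ and $a^{\otimes2}=aa'$. The positive semidefinite ordering is $\preceq$, and $a_n\sim b_n$ means $a_n/b_n\to1$. Sums over $t<n$ start at the first non-negative index for which the terms are defined.

## 2. Results

The assumptions are given first, followed by the results on estimation and on control.

### 2.1. Assumptions and notation

The innovations are adapted to a filtration $(\mathcal F_t)$ and satisfy, almost surely, for some $\sigma^2>0$ and $\lambda>2$,

$$(2.1)\qquad \mathsf E(w_{t+1}|\mathcal F_t)=0,\qquad \mathsf E(w_{t+1}^2|\mathcal F_t)=\sigma^2,\qquad \sup_t\mathsf E(|w_{t+1}|^\lambda|\mathcal F_t)<\infty.$$

The system is minimum phase:

$$(2.2)\qquad b_1+b_2\zeta+\dots+b_q\zeta^{q-1}\ne0\qquad\text{for }|\zeta|\le1.$$

No restriction is placed on $a_1,\dots,a_p$. The initial values, $\theta_0$ and $V_0$ are non-random, and

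$$(2.3)\qquad (y_t^*)\text{ is bounded and non-random}.$$

Finally, equation (1.3) must be solvable, so it is assumed that

$$(2.4)\qquad \beta_t\neq0\quad\text{for all }t\quad a.s.$$

This is automatic if $\beta_0\ne0$ and the conditional distributions of the innovations have no atoms. Indeed, $\beta_{t+1}$ either equals $\beta_t$ or is a non-constant affine function of $w_{t+1}$; see also Meyn and Caines [15].

Let $\varphi_t^\circ$ be the regressor of the ideal loop, which has the same initial values and innovations but uses $\theta$ instead of $\theta_t$ in (1.3). Its information is measured by the non-random matrix

$$D_n=I+\sum_{t<n}\mathsf E(\varphi_t^\circ\varphi_t^{\circ\prime}).$$

Let $\delta$ be the degree of the greatest common divisor of

$$A(\zeta)=a_1\zeta^{p-1}+\dots+a_p,\qquad B(\zeta)=b_1\zeta^{q-1}+\dots+b_q,$$

so that $\delta=q-1$ if $A=0$. The usual identifiability condition is $\delta=0$. It fails, for instance, when both orders are overstated.

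### 2.2. Consistency

**Theorem 2.1.** *Under Assumptions (2.1)–(2.4),*

$$|\theta_n-\theta|^2\overset{a.s.}=\mathrm O\{(\log\log n)^6/\log n\}.$$

The theorem requires neither $\delta=0$ nor any excitation by the reference signal. In particular $\beta_t$ is eventually bounded away from zero, which is what the modification in [10] was designed to secure.

In regulation $\theta'V_n\theta=R_n+\mathrm O(1)$. The next theorem then gives $\lambda_{\min}(V_n)=\mathrm O(\log n)$, so consistency holds although the sufficient condition of Lai and Wei [13] fails.

### 2.3. Stability and regret

**Theorem 2.2.** *Under Assumptions (2.1)–(2.4),*

$$R_n\overset{a.s.}\sim\sigma^2\log\det D_n.$$

*In particular, almost surely, $R_n=\mathrm O(\log n)$ and*

$$\sum_{t<n}(y_t^2+u_t^2)=\mathrm O(n),\qquad \frac1n\sum_{t=1}^n(y_t-y_t^*)^2\to\sigma^2.$$

The determinant can be evaluated in the two cases of most interest.

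**Theorem 2.3.** *Under Assumptions (2.1)–(2.4) the following hold almost surely.*

(i) *If $y_t^*=0$ then $R_n\sim\sigma^2(p+q-1-\delta)\log n$.*

(ii) *If $\delta=0$ then $R_n\sim\sigma^2\{(p+q-1)\log n+\log(1+\sum_{t=1}^ny_t^{*2})\}$.*

For $\delta=0$, part (i) is the rate of Lai [12], Lai and Wei [14] and Guo [8]. Thus estimating the gain costs nothing to first order, even without probing. Part (ii) interpolates between the constants $p+q-1$ and $p+q$. For general bounded reference signals, the bound of Guo and Chen [10] for the modified rule is of order $n^\epsilon$ times a bound for the largest squared innovation. Theorem 2.2 gives the exact logarithmic rate for the original rule.

**Remark 2.4.** The results concern one input, a delay of one period and martingale difference noise. Moving average errors and longer delays are not covered. The power of $\log\log n$ in Theorem 2.1 is not claimed to be sharp.

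## 3. Proofs

The squared estimation error is at most $Q_n/\lambda_{\min}(V_n)$, where $Q_n=|\theta_n-\theta|^2_{V_n}$. After some notation, $Q_n$ is bounded from above and $V_n$ from below. The theorems are proved last.

### 3.1. Notation

All order statements hold almost surely. The letter $C$ denotes a finite positive quantity which may depend on the sample point and change between occurrences, but does not depend on $t$ or $n$.

The supremum in (2.1) can be taken to be bounded by a constant. To see this, replace the innovations by independent $\mathsf N(0,\sigma^2)$ variables from the first time the conditional moment exceeds a given level, and let the level increase. Fix $\gamma\in(2/\lambda,1)$. Then $w_t^2=\mathrm O(t^\gamma)$ and $n^{-1}\sum_{t<n}w_t^2\to\sigma^2$.

Put $k=p+q$ and $b=b_1$. Partition $\varphi_t=(u_t,x_t')'$ and $x_t=(y_t,z_t')'$, noting that $z_t$ is $\mathcal F_{t-1}$-measurable. Define

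$$v_t=\theta'\varphi_t,\quad e_t=v_t-y^*_{t+1},\quad \rho_n=1+R_n,\quad L_n=\log(n+\rho_n),\quad \ell_n=\log\rho_n+\log\log n,$$

so that $R_n=\sum_{t<n}e_t^2$.

The initial terms in (1.2) are represented by $k$ artificial observations with $\sum\varphi^{\otimes2}=V_0$ and responses $\theta_0'\varphi$. In these, put $v=\theta'\varphi$ and $w^+=(\theta_0-\theta)'\varphi$, while $w_t^+=w_{t+1}$ for $t\ge0$. Let $\langle\cdot,\cdot\rangle_n$ be the sum of products over the artificial observations and $t=0,\dots,n-1$, with norm $\|\cdot\|_n$. The residual from regressing $u$ on $x$ in that sample is $(u|x)$. Then $Q_n$ is the squared length of the projection of $w^+$ on $\varphi$. Let

$$G_n=\langle x,x\rangle_n,\qquad \eta_n=G_n^{-1}\langle x,w^+\rangle_n,\qquad J_n=\|(u|x)\|_n^2,\qquad \tilde u_t=u_t-\langle u,x\rangle_tG_t^{-1}x_t,$$

$$h_t=|\varphi_t|^2_{V_t^{-1}},\qquad g_t=|x_t|^2_{G_t^{-1}},\qquad \alpha_t=e_t^2/(1+h_t).$$

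Thus $J_n$ is the information about the gain, and $J_n\ge J_0>0$. Partitioned inversion and (1.3) give

$$(3.1)\qquad J_{t+1}-J_t=\tilde u_t^2/(1+g_t),\qquad 1+h_t=(1+g_t)J_{t+1}/J_t,$$

$$(3.2)\qquad Q_n=(\beta_n-b)^2J_n+|\eta_n|^2_{G_n},$$

$$(3.3)\qquad e_t=(\theta-\theta_t)'\varphi_t=(b-\beta_t)\tilde u_t-\eta_t'x_t.$$

Two forms of the martingale strong law of Chow [3] are used. Let $X_t$ and $a_t$ be $\mathcal F_t$-measurable scalars, with $a_t\geq0$ bounded, and let $\xi_{t+1}$ be martingale differences with bounded conditional variances. Then

$$(3.4)\qquad \sum_{t<n}X_t\xi_{t+1}=\mathrm o\Big(\sum_{t<n}X_t^2\Big)+\mathrm O(1),\qquad \sum_{t<n}a_t(w_{t+1}^2-\sigma^2)=\mathrm o\Big(\sum_{t<n}a_t\Big)+\mathrm O(1).$$

Next, let $X_t$ be $\mathcal F_t$-measurable vectors, and let $H_0$ be positive definite. Put $H_n=H_0+\sum_{t<n}X_t^{\otimes2}$, $S_n=S_0+\sum_{t<n}X_t\xi_{t+1}$ and $\mathcal Q_n=|S_n|^2_{H_n^{-1}}$. With $\mathsf h_t=|X_t|^2_{H_t^{-1}}$ and $\hat\xi_t=X_t'H_t^{-1}S_t$, rank one updating gives

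$$(3.5)\qquad \mathcal Q_{t+1}-\mathcal Q_t=\frac{\mathsf h_t\xi_{t+1}^2+2\hat\xi_t\xi_{t+1}-\hat\xi_t^2}{1+\mathsf h_t},\qquad 1+\mathsf h_t=\frac{\det H_{t+1}}{\det H_t}.$$

Summing (3.5) and applying (3.4) yields the following result of Lai and Wei [13].

**Lemma 3.1.** *If $\xi=w$ then*

$$\mathcal Q_n+\{1+\mathrm o(1)\}\sum_{t<n}\frac{\hat\xi_t^2}{1+\mathsf h_t}=\{\sigma^2+\mathrm o(1)\}\sum_{t<n}\frac{\mathsf h_t}{1+\mathsf h_t}+\mathrm O(1).$$

*The sum on the right is at most $\log(\det H_n/\det H_0)$.*

### 3.2. Asymptotic analysis of $Q_n$

Assumptions (2.1)–(2.4) are in force from now on. Stability is not yet known, so the bounds are stated in terms of $\rho_n$.

#### 3.2.1. Comparison with the ideal loop

Solving $v_t=\theta'\varphi_t$ for $u_t$ gives a state equation

$$(3.6)\qquad x_{t+1}=Fx_t+\kappa v_t+\iota w_{t+1},$$

where $\iota$ is the first unit vector. The non-zero eigenvalues of $F$ are zeros of $B$, so $F$ is stable by (2.2). Since $v_t=y_{t+1}^*+e_t$, linearity gives

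$$\varphi_t=\varphi_t^w+\varphi_t^*+\varphi_t^e,\qquad \varphi_t^w=\sum_{j=0}^{t-1}\Phi_jw_{t-j},\qquad \varphi_t^e=\sum_{j=0}^t\Psi_je_{t-j}.$$

Here $\Phi_j$ and $\Psi_j$ decrease geometrically, $\varphi_t^*$ is bounded and non-random, and $\varphi_t^\circ=\varphi_t^w+\varphi_t^*$. Moreover $\theta'\varphi_t^w=0$, and $\Psi_0$ is the first unit vector divided by $b$. Let $\Omega=\sigma^2\sum_j\Phi_j^{\otimes2}$, with block $\Omega_x$ corresponding to $x_t$.

Two sequences of positive definite matrices are called equivalent if each is bounded by $C$ times the other.

**Lemma 3.2.** *The matrix $D_n$ is equivalent to $I+n\Omega+\sum_{t<n}\varphi_t^{*\otimes2}$, and*

$$(C\rho_n)^{-1}D_n\preceq V_n\preceq C\rho_nD_n.$$

*Proof of Lemma 3.2.* Put $H_n=I+\sum_{t<n}\varphi_t^{*\otimes2}$. The first claim holds since $\mathsf E\varphi_t^{w\otimes2}\to\Omega$ geometrically.

The vectors $\varphi_t^w$ lie in the range of $\Omega$. The strong law for stable autoregressions gives $n^{-1}\sum_{t<n}\varphi_t^{w\otimes2}\to\Omega$, see for instance ([17], Lemma 3.9). The vector $H_n^{-1/2}\sum_{t<n}\varphi_t^*w_{t-j}$ is $\mathrm O\{(\log n)^{1/2}\}$ for fixed $j$ by Lemma 3.1, and its norm is at most $(\sum_{t<n}w_t^2)^{1/2}$ for every $j$. Summing against $\Phi_j$ shows

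$$H_n^{-1/2}\sum_{t<n}\varphi_t^*\varphi_t^{w\prime}=\mathrm o(n^{1/2}).$$

Hence $I+\sum_{t<n}\varphi_t^{\circ\otimes2}$ is equivalent to $H_n+n\Omega$, and so to $D_n$.

Finally $\sum_{t<n}|\varphi_t^e|^2\le CR_n$. Therefore $V_n\preceq C(D_n+\rho_nI)$ and $D_n\preceq C(V_n+\rho_nI)$. Now use $I\preceq D_n$ and $I\preceq CV_n$. □

Lemmas 3.1 and 3.2 imply

$$(3.7)\qquad Q_n+\sum_{t<n}\alpha_t+\sum_{t<n}\min(h_t,1)=\mathrm O(L_n),\qquad |\varphi_t^w|^2_{V_t^{-1}}\le C\rho_t(t+1)^{\gamma-1}.$$

Let $\check\varphi_t=\varphi_t-\Psi_0e_t$, which differs from $\varphi_t$ in the first coordinate only. By (3.3) and (3.7),

$$(3.8)\qquad \beta_te_t/b=(\theta-\theta_t)'\check\varphi_t,\qquad g_t\le|\check\varphi_t|^2_{V_t^{-1}}\le C\rho_t.$$

#### 3.2.2. Large inputs

A small $\beta_t$ can cause an arbitrarily large input. The next lemma shows that the resulting regret is matched by information about the gain. As in Guo and Chen [10], the argument starts from the bound on $\sum\alpha_t$.

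Let $\Gamma_n$ be the product of $J_{t+1}/J_t$ over those $t<n$ for which $|\beta_t|<|b|/2$. Then $1\le\Gamma_n\le J_n/J_0$.

**Lemma 3.3.** *For some constant $K$, it holds that $\rho_n=\mathrm O(\Gamma_nL_n^K)$. Consequently $L_n=\mathrm O(\log n+\log\Gamma_n)$.*

*Proof of Lemma 3.3.* For $\mu\ge1$ put $\bar h_t=\varphi_t'(V_t+\mu I)^{-1}\varphi_t\le h_t$. The determinant formula in (3.5) gives

$$(3.9)\qquad \prod_{t<n}\frac{1+h_t}{1+\bar h_t}\le\det(I+\mu V_0^{-1})\le(C\mu)^k.$$

The decomposition of $\varphi_t$ and (3.7) give

$$(3.10)\qquad \bar h_t\le C\min\{\rho_t(t+1)^{\gamma-1},(t+1)^\gamma/\mu\}+C\rho_{t+1}/\mu.$$

Take $n$ large and $\mu=L_n^4$. Call $t<n$ exceptional if $1+h_t>\mu^{1/2}(1+\bar h_t)$. By (3.9) there are at most $4k$ exceptional times.

At any other time, apply (3.10), distinguishing whether or not $(t+1)^{1-\gamma}\ge\mu$. With $K_0=1/2+\gamma/(1-\gamma)$ this gives

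$$\rho_{t+1}-\rho_t=\alpha_t(1+h_t)\le C\alpha_t(\mu^{K_0}+\mu^{-1/2}\rho_{t+1}).$$

Since $\sum_{t<n}\alpha_t=\mathrm O(L_n)=\mathrm o(\mu^{1/2})$, these steps together multiply $\rho$ by a bounded factor and add $\mathrm O(L_n\mu^{K_0})$.

Consider an exceptional time. If $|\beta_t|\ge|b|/2$, then (3.8) gives $e_t^2\le CQ_t\rho_t\le CL_n\rho_t$. Otherwise (3.1) and (3.8) give

$$e_t^2=\alpha_t(1+g_t)J_{t+1}/J_t\le CL_n\rho_tJ_{t+1}/J_t.$$

The exceptional steps therefore multiply $\rho$ by at most $(CL_n)^{4k}\Gamma_n$ in all. This proves the first claim, and the second follows by taking logarithms. □

**Lemma 3.4.** *For each $\epsilon>0$, it holds that $\sum_{t<n}\min(h_t,1)^{1+\epsilon}=\mathrm O(\ell_n)$.*

*Proof of Lemma 3.4.* Take $\mu=\rho_nL_n^{1/\epsilon}$, so that $\log\mu=\mathrm O(\ell_n)$, and put $t_0=\mu^{1/(1-\gamma)}$. By (3.7) the terms with $t<t_0$ contribute $\mathrm O\{\log(t_0+\rho_n)\}=\mathrm O(\ell_n)$.

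For $t_0\le t<n$, (3.10) gives $\bar h_t\le CL_n^{-1/\epsilon}$. The terms with $h_t\le2\bar h_t$ then contribute $\mathrm O(1)$ by (3.7). For the remaining terms $\min(h_t,1)\le C\log\{(1+h_t)/(1+\bar h_t)\}$, so they contribute $\mathrm O(\log\mu)$ by (3.9). □

#### 3.2.3. An iterated logarithm bound

The next proof uses a countable family of non-random normalising matrices. Devices of this kind are familiar for self-normalised martingales, see de la Peña, Klass and Lai [5].

**Lemma 3.5.** *It holds that $Q_n=\mathrm O(\ell_n^3)$.*

*Proof of Lemma 3.5.* The artificial observations contribute a bounded term. Write $w_{t+1}=w^{(1)}_{t+1}+w^{(2)}_{t+1}$, where $w^{(1)}_{t+1}$ is $w_{t+1}1(h_tw_{t+1}^2\le1)$ minus its conditional mean. With $\epsilon=\lambda/2-1$,

$$h_t(w^{(1)}_{t+1})^2\le4,\qquad \mathsf E\{(w^{(1)}_{t+1})^2|\mathcal F_t\}\le\sigma^2,\qquad \mathsf E\{(w^{(2)}_{t+1})^2|\mathcal F_t\}\le C\min(h_t,1)^\epsilon.$$

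The two parts are treated separately, using (3.5) with $X_t=\varphi_t$ and $S_0=0$. Putting $\tilde\xi_t=\hat\xi_t/(1+\mathsf h_t)$, that identity implies

$$(3.11)\qquad \mathcal Q_n\le\sum_{t<n}\frac{\mathsf h_t\xi_{t+1}^2}{1+\mathsf h_t}+\sum_{t<n}(2\tilde\xi_t\xi_{t+1}-\tilde\xi_t^2),\qquad \tilde\xi_t^2\le\mathcal Q_t\mathsf h_t.$$

First take $\xi=w^{(2)}$ and $H_0=V_0$. The second sum in (3.11) is bounded above by (3.4). Let $T_n$ be the sum of the conditional means of the terms in the first sum, so $T_n=\mathrm O(\ell_n)$ by Lemma 3.4. Dividing term $t$ by $(1+T_{t+1})^2$ gives a non-negative series with finite expectation. Hence the first sum is $\mathrm O\{(1+T_n)^2\}=\mathrm O(\ell_n^2)$.

Next take $\xi=w^{(1)}$. For $j\ge3$ let $n_j$ be the first $n$ with $j\le\log\det D_n<j+1$, if there is one. For $i\ge0$ put

$$m=i+\log j,\qquad H_0=V_0+j^{-1}\mathrm e^{-i}D_{n_j},$$

so that $\mathsf h_t\le h_t$. Stop the sums in (3.11) at the first $t$ for which $\mathcal Q_t>m^3$ or $\log(\det H_{t+1}/\det H_0)>4km$.

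The terms of the first stopped sum lie in $[0,4]$, and their conditional means add to at most $4km\sigma^2$. As $\mathrm e^x\le1+14x$ on $[0,4]$, that sum exceeds $m^3/2$ with probability at most $\exp(56km\sigma^2-m^3/2)$.

In the second stopped sum $|\tilde\xi_t\xi_{t+1}|\le2m^{3/2}$. Since $\mathrm e^x\le1+x+x^2$ for $|x|\le1$, the exponential of that sum divided by $4m^{3/2}$ is a supermartingale for large $m$. The sum therefore ever exceeds $m^3/2$ with probability at most $\exp(-m^{3/2}/8)$.

These probabilities are summable over $(i,j)$. Thus, for all but finitely many pairs, $\mathcal Q_n\le m^3$ whenever $\log(\det H_n/\det H_0)\le4km$.

For a given large $n$, choose $j=\lfloor\log\det D_n\rfloor$ and $i=\lceil\log\rho_n\rceil$. Then $j$ is of exact order $\log n$, and $m=\mathrm O(\ell_n)$. Since $D_n$ is increasing, $D_{n_j}\preceq D_n\preceq\mathrm eD_{n_j}$. Once $j$ exceeds the constant in Lemma 3.2, it follows that

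$$H_n\preceq2V_n\preceq2\mathrm e^{2i+1}j^2H_0.$$

The determinant condition is then met, and $|S_n|^2_{V_n^{-1}}\le2\mathcal Q_n\le2m^3$. □

### 3.3. Asymptotic analysis of $V_n$

The directions of $x_t$ which the innovations do not reach are isolated first. They are then partitioned in two ways, which leads to a lower bound for $J_n$ and finally for $\lambda_{\min}(V_n)$.

#### 3.3.1. A two-way decomposition

The range of $\Omega_x$ is the span of $\iota,F\iota,F^2\iota,\dots$. Its codimension is $\delta$. Indeed, in the noise component the output is $w_t$ and the input is $w_t$ filtered through $-A/B$, up to a shift. The linear forms in $x_t$ which annihilate this component therefore correspond to solutions of

$$P_1B=P_2A,\qquad \deg P_1\le p-1,\quad \deg P_2\le q-2.$$

These solutions are $(A,B)/\gcd(A,B)$ multiplied by a polynomial of degree less than $\delta$.

Let the rows of $N$ be a basis of the null space of $\Omega_x$, and put $\psi_t=Nx_t$. As $N\iota=0$, the vector $\psi_t$ is a linear function of $z_t$. By (3.6) it obeys a stable recursion driven by $v_t$ alone. That recursion is controllable, since $v$ and $w$ together can steer $x$ anywhere. The basis can thus be chosen in companion form, so that for a scalar sequence $\pi_t$ and a fixed vector $d$,

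$$\psi_t=(\pi_{t-1},\dots,\pi_{t-\delta})',\qquad v_t=\pi_t+d'\psi_t.$$

If $\delta=0$ then $\psi_t$ is empty and $\pi_t=v_t$. Put $\boldsymbol\pi_t=(\pi_t,\dots,\pi_{t-\delta})'$.

Every linear form in $\varphi_t$ has a unique representation $a'\varphi_t=P'\boldsymbol\pi_t+c'x_t$ with $c$ in the range of $\Omega_x$. Since $\boldsymbol\pi_t$ has no noise component, $a'\Omega a=c'\Omega_xc$. Lemma 3.2 then gives, for $1\le m\le n$,

$$(3.12)\qquad |c|^2\le C\frac{\rho_n}n|a|^2_{V_n},\qquad \sum_{t<m}(c'x_t)^2\le C\frac mn\rho_n^2|a|^2_{V_n}.$$

This applies in particular to the residual $\varepsilon_t=v_t-c_n'x_t$, where $c_n=G_n^{-1}\langle x,v\rangle_n$. As $(v|x)=b(u|x)$, one has $\|\varepsilon\|_n^2=b^2J_n$, and hence $|c_n|^2\le CJ_n$. Separating the part of $c_n$ in the range of $\Omega_x$ yields

$$(3.13)\qquad v_t=d_n'\psi_t+\bar c_n'x_t+\varepsilon_t,\qquad |d_n|^2\le CJ_n,\qquad \sum_{t<m}(\bar c_n'x_t)^2\le C\frac mn\rho_n^2J_n.$$

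Now write the regressor $y$ as $w^-+v^-$. Here $w_t^-=w_t$ and $v_t^-=v_{t-1}$ for $t\ge1$, while $w^-=0$ at $t=0$ and in the artificial observations. The next lemma is the counterpart of Lemma 3.2 in [17]. When $J_n$ is small, it allows $y_t$ to be replaced by its innovation once $z_t$ has been partialled out.

**Lemma 3.6.** *It holds that $\|(v^-|z)\|_n^2=\mathrm O(\rho_n^2J_n)$.*

*Proof of Lemma 3.6.* The vector $\boldsymbol\pi_t$ can be partitioned as $(\pi_t,\psi_t')'$ or as $(\psi_{t+1}',\pi_{t-\delta})'$. Taking Schur complements in both ways gives

$$\det\Big(I+\sum_{t<n}\boldsymbol\pi_t^{\otimes2}\Big)=\mathsf F_n\det\Big(I+\sum_{t<n}\psi_t^{\otimes2}\Big)=\mathsf B_n\det\Big(I+\sum_{t<n}\psi_{t+1}^{\otimes2}\Big),$$

where

$$\mathsf F_n=\min_c\Big\{1+|c|^2+\sum_{t<n}(\pi_t-c'\psi_t)^2\Big\},$$

$$\mathsf B_n=\min_c\Big\{1+|c|^2+\sum_{t<n}(\pi_{t-\delta}-c'\psi_{t+1})^2\Big\}.$$

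The two determinants involving $\psi$ may be large, but they nearly cancel, because

$$I+\sum_{t<n}\psi_t^{\otimes2}\preceq(1+|\psi_0|^2)\Big(I+\sum_{t<n}\psi_{t+1}^{\otimes2}\Big).$$

Hence $\mathsf B_n\le C\mathsf F_n$. Choosing $c=d_n-d$ and using (3.13) shows $\mathsf F_n\le C\rho_n^2J_n$.

Finally, $v_t$ is a fixed linear function of $\psi_{t+1}$ and $\pi_{t-\delta}$, and $\psi_{t+1}$ is a fixed linear function of $z_{t+1}$. Therefore $\|(v^-|z)\|_n^2\le C\mathsf B_n$. □

#### 3.3.2. The information about the gain

Define $W_n=\sum_{t=1}^{n-1}w_tw_{t+1}$ and $f_t=W_{t-1}w_t/t$. The following lemma is a case of the quadratic strong law for martingales.

**Lemma 3.7.** *It holds that $W_n^2=\mathrm O\{n(\log n)^\gamma\}$ and $\sum_{t<n}f_t^2\sim\sigma^6\log n$.*

*Proof of Lemma 3.7.* Burkholder's inequality bounds $\mathsf E\max_{t\le n}|W_t|^\lambda$ by a constant times $n^{\lambda/2}$. Since $\gamma\lambda/2>1$, the first claim follows from the Borel–Cantelli lemma along $n=2^j$.

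Summing the increments of $W_t^2/t$ gives

$$\frac{W_n^2}n+\sum_{t<n}\frac{W_t^2}{t(t+1)}=\sum_{t<n}\frac{w_t^2w_{t+1}^2}{t+1}+2\sum_{t<n}\frac{W_tw_tw_{t+1}}{t+1}.$$

The strong law for martingale differences bounded in $L^{\lambda/2}$ gives $n^{-1}\sum_{t<n}w_t^2w_{t+1}^2\to\sigma^4$. The first sum on the right is therefore asymptotic to $\sigma^4\log n$. In the last sum the squared weights on $w_{t+1}$ add to $\mathrm O\{(\log n)^{1+\gamma}\}$, so that sum is $\mathrm o(\log n)$ by Lemma 3.1.

Thus $\sum_{t<n}W_{t-1}^2/t^2\sim\sigma^4\log n$, and the second part of (3.4) completes the proof. □

**Lemma 3.8.** *For large $n$, it holds that $J_n\ge\log n/\{C(\log\log n)^3\}$.*

*Proof of Lemma 3.8.* Only those $n$ with $J_n\le(\log n)^2$ need be considered. Along these, write $\mathrm O^*(a)$ for a quantity bounded by $Ca$ times a fixed power of $\log n$, uniformly in $t\le n$. Lemmas 3.3 and 3.5, with (3.2), (3.7) and (3.8), give

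$$(3.14)\qquad \rho_n=\mathrm O^*(1),\qquad \sum_{t<n}g_t=\mathrm O^*(1),\qquad (\beta_t-b)^2+|\eta_t|^2_{G_t}\le C(\log\log n)^3.$$

Let $\mathcal T=\{t:n^{1/4}\le t<n^{1/2}\}$ and $U_n=\sum_{t\in\mathcal T}f_t^2$. By Lemma 3.7, $U_n\sim(\sigma^6/4)\log n$, while $\max_{t\in\mathcal T}|f_t|$ is bounded by a negative power of $n$. The proof compares two expressions involving $s_t=\iota'\eta_t$, the coefficient on $y_t$.

First, partitioned inversion gives

$$s_t=\frac{\langle w^+,(y|z)\rangle_t}{\|(y|z)\|_t^2},\qquad (y|z)=(w^-|z)+(v^-|z).$$

By Lemma 3.1, the projections of $w^-$ on $z$ and of $w^+$ on $(v^-,z)$ have squared lengths $\mathrm O(\log n)$. By Lemma 3.6, $\|(v^-|z)\|_t^2=\mathrm O^*(1)$. The numerator is therefore $W_t+\mathrm O^*(1)$, and the denominator is $\{\sigma^2+\mathrm o(1)\}t$ for $t\ge n^{1/4}-1$. Hence

$$(3.15)\qquad s_{t-1}w_t=\{\sigma^{-2}+\mathrm o(1)\}f_t+\mathrm O^*(|w_t|/t),\qquad t\in\mathcal T.$$

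For all $t\le n$, Lemma 3.2 also gives $s_t^2\le Q_t\,\iota'G_t^{-1}\iota=\mathrm O^*\{1/(t+1)\}$, as $\iota$ lies in the range of $\Omega_x$.

Secondly, the least squares recursion gives $\eta_t'x_t=\eta_{t-1}'x_t+\chi_t$, where

$$\chi_t=x_t'G_t^{-1}x_{t-1}(w_t-\eta_{t-1}'x_{t-1}),\qquad (x_t'G_t^{-1}x_{t-1})^2\le\frac{g_tg_{t-1}}{1+g_{t-1}}.$$

The Cauchy–Schwarz inequality, (3.4) and (3.14) show $\sum_{t<n}|\chi_t|=\mathrm O^*(1)$. Inserting this recursion and (3.13) in (3.3) yields

$$(3.16)\qquad s_{t-1}w_t=(b-\beta_t)\tilde u_t-\varepsilon_t-\bar c_n'x_t-\chi_t-r_t,$$

where

$$r_t=(1,d_n')X_t,\qquad X_t=\begin{pmatrix}\eta_{t-1}'(x_t-\iota w_t)-y^*_{t+1}\\ \psi_t\end{pmatrix}.$$

The vector $X_t$ is $\mathcal F_{t-1}$-measurable and does not depend on $n$. Every other term in (3.16) has a sum of squares over $t<n$ which is $\mathrm O^*(1)$, by (3.1), (3.13) and (3.14). The same is then true of $r_t$.

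Now multiply (3.16) by $f_t$ and sum over $\mathcal T$. By (3.15) the left side becomes $\{\sigma^{-2}+\mathrm o(1)\}U_n$. The terms on the right are bounded as follows.

(a) If $g_t\le1$ then $\tilde u_t^2\le2(J_{t+1}-J_t)$. By (3.14) these times contribute at most $C\{U_nJ_n(\log\log n)^3\}^{1/2}$ to the first term. There are $\mathrm O^*(1)$ times with $g_t>1$, each with $(b-\beta_t)\tilde u_t=\mathrm O^*(1)$. They contribute $\mathrm o(1)$, because $\max_{\mathcal T}|f_t|$ is polynomially small.

(b) The term in $\varepsilon_t$ is at most $|b|(U_nJ_n)^{1/2}$ in absolute value.

(c) The term in $\bar c_n'x_t$ is $\mathrm O^*(n^{-1/4})$, by (3.13) with $m=\lceil n^{1/2}\rceil$.

(d) The term in $\chi_t$ is at most $\max_{\mathcal T}|f_t|\sum_{t<n}|\chi_t|=\mathrm o(1)$ in absolute value.

(e) Apply Lemma 3.1 to the regressors $t^{-1/2}W_{t-1}X_t$ and the innovations $w_t$. These regressors are polynomially bounded in $n$ for $t\le n$. Uniformly in $m\le n$,

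$$\Big|\sum_{t<m}t^{1/2}f_tr_t\Big|^2\le C\log n\Big(1+|d_n|^2+\sum_{t<m}\frac{W_{t-1}^2}t\,r_t^2\Big)=\mathrm O^*(1).$$

Summation by parts then gives $\sum_{t\in\mathcal T}f_tr_t=\mathrm O^*(n^{-1/8})$.

Altogether $U_n\le C\{U_nJ_n(\log\log n)^3\}^{1/2}+\mathrm o(1)$. Since $U_n$ is of exact order $\log n$, the result follows. □

**Lemma 3.9.** *It holds that $\beta_n\to b$, $\rho_n=\mathrm O\{(\log n)^K\}$ and $Q_n=\mathrm O\{(\log\log n)^3\}$.*

*Proof of Lemma 3.9.* By (3.2), $(\beta_n-b)^2\le Q_n/J_n$. Along those $n$ with $J_n\le(\log n)^2$, this vanishes by Lemmas 3.3, 3.5 and 3.8. Along the remaining $n$ it is $\mathrm O\{(\log n+\log J_n)/J_n\}$ by (3.7) and Lemma 3.3, and so vanishes again.

Hence $|\beta_t|<|b|/2$ only finitely often, and $\Gamma_n$ is bounded. Lemmas 3.3 and 3.5 now give the other claims. □

#### 3.3.3. The smallest eigenvalue

The symmetry between forward and backward regressions is used once more, now in its Toeplitz form. The argument is a version of the bound of Cybenko [4] for the smallest eigenvalue of a Toeplitz matrix.

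**Lemma 3.10.** *For large $n$, it holds that $\lambda_{\min}(V_n)\ge\log n/\{C(\log\log n)^3\}$.*

*Proof of Lemma 3.10.* It suffices to consider unit vectors $a$ with $|a|^2_{V_n}\le\log n$. Write $a'\varphi_t=P'\boldsymbol\pi_t+c'x_t$ as above. By (3.12) and Lemma 3.9, uniformly in such $a$,

$$|c|\to0,\qquad \sum_{t<\sqrt n}(c'x_t)^2\to0.$$

In particular $|P|$ is bounded away from zero.

The process $\psi_t$ is a bounded sequence plus a stable filter of $e_t$. By Lemma 3.9 there is thus an integer $m\in[\sqrt n/2,\sqrt n]$ with $|\psi_m|\le C$. Set $\pi_t$ to zero outside $-\delta\le t<m$, and let $\mathcal E(P)$ be the sum of $(P'\boldsymbol\pi_t)^2$ over all integers $t$ for this truncated sequence. The boundary terms involve only $\psi_0$ and $\psi_m$, so

$$0\le\mathcal E(P)-\sum_{t<m}(P'\boldsymbol\pi_t)^2\le C|P|^2.$$

Identify $P$ with the polynomial $\sum_{i=0}^\delta P_i\zeta^i$. By Parseval's identity, $\mathcal E(P)$ and $|P|$ depend only on its modulus on the unit circle. Reflect its zeros out of the open unit disc, removing any zeros at the origin, to obtain a real polynomial $\tilde P$ with the same modulus on the circle. The absolute values of the coefficients of $\tilde P/\tilde P_0$ add to at most $2^\delta$. Hence $\tilde P_0^2\ge4^{-\delta}|P|^2$.

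Moreover $\tilde P'\boldsymbol\pi_t/\tilde P_0=v_t-\tilde c'x_t$ for a vector $\tilde c$ of bounded norm. Its sum of squares over $t<m$ is at least $b^2J_m-C$, where $C$ accounts for the artificial observations. Since $\mathcal E(P)=\mathcal E(\tilde P)$,

$$\sum_{t<m}(P'\boldsymbol\pi_t)^2\ge|P|^2(4^{-\delta}b^2J_m-C).$$

Finally $|a|^2_{V_n}\ge\frac12\sum_{t<m}(P'\boldsymbol\pi_t)^2-\mathrm o(1)$, and Lemma 3.8 applies to $J_m$. □

### 3.4. Proof of the result on consistency

*Proof of Theorem 2.1.* Insert Lemmas 3.9 and 3.10 in $|\theta_n-\theta|^2\le Q_n/\lambda_{\min}(V_n)$. □

### 3.5. Proofs of results on stability and regret

*Proof of Theorem 2.2.* Put $E_t=\max_{i\le t}e_i^2$. The decomposition of $\varphi_t$ and (3.7) give

$$h_t\le C\rho_t(t+1)^{\gamma-1}+C(1+E_t)/\lambda_{\min}(V_t).$$

By Lemmas 3.9 and 3.10 it follows that $e_t^2\le Q_th_t=\mathrm o(1+E_t)$. Hence $E_t$ is bounded, and then $h_t\to0$.

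Lemma 3.2 shows $\log\det V_n=\log\det D_n+\mathrm O(\log\log n)$. Also, $\log\det D_n$ is of exact order $\log n$, because $\Omega\ne0$. As $h_t\to0$,

$$\sum_{t<n}\frac{h_t}{1+h_t}\sim\log\det V_n\sim\log\det D_n.$$

Since $Q_n=\mathrm o(\log n)$, Lemma 3.1 gives $\sum_{t<n}\alpha_t\sim\sigma^2\log\det D_n$. Using $h_t\to0$ again, $R_n\sim\sum_{t<n}\alpha_t$.

The last two claims follow from $\sum_{t<n}|\varphi_t^\circ|^2=\mathrm O(n)$, $\sum_{t<n}|\varphi_t^e|^2\le CR_n$ and $y_{t+1}-y_{t+1}^*=w_{t+1}+e_t$. □

*Proof of Theorem 2.3.* Use Lemma 3.2 in the coordinates $(v_t,x_t')'$, in which $\Omega$ becomes $\mathrm{diag}(0,\Omega_x)$.

(i) Here $\varphi_t^*$ decreases geometrically, so $D_n$ is equivalent to $I+n\Omega$. The rank of $\Omega_x$ is $p+q-1-\delta$.

(ii) Here $\Omega_x$ is positive definite. The first coordinate of $\varphi_t^*$ becomes $y^*_{t+1}$, and the others are bounded. By the triangle inequality, $D_n$ is equivalent in these coordinates to $\mathrm{diag}(1+\sum_{t=1}^ny_t^{*2},\,nI_{p+q-1})$.

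In both cases the result follows from Theorem 2.2. □
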